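\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Aff}{\mathfrak A}
\newcommand{\sN}{\mathsf N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The Dimension of Affine $V$-Variable Fractals in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dimension of the random fractals generated by finitely many affine iterated function systems in the plane, at every level $V=1,2,\dots,\infty$ of the hierarchy of Barnsley, Hutchinson and Stenflo. Suppose that the maps have no common fixed point and that their linear parts are strongly irreducible and not conformal. Then, unless two branches of a construction tree can produce exactly the same map, the Hausdorff and box dimensions are almost surely given by the zero of the singular value pressure. The maps are fixed, not generic, and no separation condition is imposed. This follows from a dimension formula for self-affine measures in a random environment, in which exact overlaps are allowed as well.
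\end{abstract}
\maketitle

\section{Introduction and Notation}

\subsection{Affine Fractals and Random Affine Fractals.}

Barnsley, Hutchinson and Stenflo \cite{BHS1} built a hierarchy of random fractals from a finite family of iterated function systems (IFSs). It runs from homogeneous random fractals ($V=1$), through the $V$-variable ones, to standard random fractals ($V=\infty$). For similitudes obeying the open set condition the dimension is the zero of a pressure function \cite{BHS2}; see also \cite{FHH}, \cite{dW}. However, the pictures which motivate the theory are drawn with affine and projective maps whose pieces may overlap, and that formula does not apply to them.

For a single affine IFS, Falconer \cite{Fa} found the dimension for almost every choice of translations. Building on Hochman \cite{Ho}, B\'ar\'any, Hochman and Rapaport \cite{BHR} and Hochman and Rapaport \cite{HR} obtained Falconer's value for individual planar systems, under the strong open set condition and under exponential separation respectively. For higher dimensions see \cite{LPZ}. For similitudes of the line, separation was recently removed by OpenAI \cite{OA} and by Kittle and Kogler \cite{KK}; see \cite{Ra} for diagonal maps. As is stressed in \cite{KK}, that method depends on commutativity.

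For affine $V$-variable fractals, the expected formula was proved for almost every choice of translations in \cite{J1}, \cite{J2} and \cite{J3}. Other work on random affine fractals uses independent perturbations with a density \cite{JPS}, or diagonal or triangular maps \cite{GL}, \cite{Ma}.

In this paper we prove the formula for \emph{every} planar family which satisfies the algebraic hypotheses of \cite{HR} and has no exact overlaps, and for every $V\le\infty$ (Theorem \ref{sets}). Thus the exact overlaps conjecture holds for such families throughout the hierarchy. The hypotheses are imposed only on the family as a whole. For example, each individual IFS may be a carpet in its own coordinates.

\subsection{An Example.}

Consider the curves with which \cite{BHS1} opens. There are two IFSs $F^1$ and $F^2$, of two maps each. With
\[
Q=\frac18\begin{pmatrix}4&-3\\4&3\end{pmatrix},\qquad J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},
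\]
the linear parts are $Q,JQJ$ in $F^1$ and $JQ,QJ$ in $F^2$. In each IFS the first map fixes $(\frac14,\frac12)$ and the second fixes $(\frac34,\frac12)$.

The eigenvalues of $Q$ are not real, and their ratio is not a root of unity because $(\operatorname{tr}Q)^2/\det Q=49/24$. So no finite set of lines is invariant. The eigenvalues of $JQ$ have different moduli. Now multiply the four matrices by $8$ and reduce modulo $4$. The second column of a product is $\pm(1,-1)$ if its first factor comes from $Q$ or $QJ$, and is $\pm(1,1)$ otherwise. Hence two branches which part at a node never give the same map, and Theorem \ref{sets} applies.

In any tree the linear parts at level $k$ are, up to a final factor $J$, the $2^k$ products $J^{\delta_1}Q\cdots J^{\delta_k}Q$ with $\delta_i\in\{0,1\}$. So the pressure does not depend on the tree. We conclude that, for every $V\le\infty$, almost all of these curves have dimension equal to the affinity dimension of $F^1$. Estimating singular values by determinants and by $\|Q\|$ places this number between $1.41$ and $1.55$.

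\subsection{The structure of this paper.}

Section \ref{s2} states the main theorems and reviews random matrix products. Section \ref{s3} concerns observations made in Gaussian noise. It contains a short substitute for the inverse theorem of \cite{Ho}, based, like \cite{KK}, on conditional variance. Section \ref{s4} gives a random environment form of the Ledrappier--Young formula of \cite{BK} and \cite{Fe}. It also shows that a measure of less than full dimension is rough at every scale; compare the uniform nonsaturation in \cite{OA}.

Section \ref{s5} is the centre of the paper. We show that a small random affine perturbation can be detected from one sample of the perturbed measure, however close together its possible values are. The idea of adding independent copies comes from \cite{OA} and \cite{KK}, where commutativity forces the sum to \emph{lose} entropy. We first conjugate the copies by independent random words, so that the sum \emph{keeps} its entropy.

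Section \ref{s6} proves the formula for measures. We follow the order of \cite{BHR} and \cite{HR}, treating projections first and the transverse direction afterwards. The idea of Lemma \ref{Ldet} is also from \cite{HR}. Section \ref{s7} deduces the formula for sets.

\subsection{Some Notation.}

The singular values of a matrix are $\sigma_1\ge\sigma_2$. We write $\Aff$ for the six-dimensional space of affine maps $D(x)=Bx+v$ of $\R^2$, regarded as vector fields, with the Euclidean norm $\|D\|$ of the coefficients. If $g$ is an invertible affine map with linear part $A$, then $g^*D=A^{-1}D\circ g$, so that $g^{-1}\circ(\mathrm{id}+D)\circ g=\mathrm{id}+g^*D$.

Entropy and mutual information are $H$ and $I$, with natural logarithms. The symbol $\sN$, with or without decoration, is a standard Gaussian vector independent of the variables being observed. Positive constants $c,C$ may change from line to line, while numbered constants are fixed.

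\section{SuperIFSs and Random Environments}\label{s2}

\subsection{$V$-Variable Fractal Sets}

\begin{definition}
A family of invertible affine maps of $\R^2$ is non-degenerate if the maps have no common fixed point, their linear parts preserve no finite non-empty set of lines, and some product of the linear parts has eigenvalues of different moduli.
\end{definition}

The Zariski closure $\Gamma$ of the group generated by such a family contains $SL_2(\R)\ltimes\R^2$. Indeed, it is standard that the linear parts of $\Gamma$ include $SL_2(\R)$. So $\Gamma$ contains either all translations or only the trivial one. In the latter case an element with linear part $-\mathrm{id}$ would be central, and its fixed point would be common to all the maps.

Let $F^n=\{f^n_1,\dots,f^n_M\}$, $1\le n\le N$, be IFSs of invertible affine Euclidean contractions of $\R^2$, with $M\ge2$, and let $P_n>0$ be probabilities. A code tree $\tau$ gives a label in $\{1,\dots,N\}$ to each node $i=i_1\dots i_k$ of the $M$-fold tree. Put
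\[
f_i=f^{\tau(\emptyset)}_{i_1}\circ f^{\tau(i_1)}_{i_2}\circ\dots\circ f^{\tau(i_1\dots i_{k-1})}_{i_k},
\]
and let $K(\tau)$ be the set of limits of $f_i(0)$ along infinite branches.

For $V=\infty$ the labels are independent with law $(P_n)$. For $V<\infty$ we use the law of \cite[Section 4.3]{BHS1}. For each level and each ``screen'' $v\in\{1,\dots,V\}$, choose a label with law $(P_n)$ and $M$ uniformly distributed screens, all independently. The root lies on screen $1$. A node receives the label chosen for its level and screen, and its children lie on the corresponding $M$ screens.

For a matrix or an affine map let $\varphi^\alpha=\sigma_1^\alpha$ if $0\le\alpha\le1$, and $\varphi^\alpha=\sigma_1\sigma_2^{\alpha-1}$ if $1\le\alpha\le2$. Put $Z_k(\alpha)=\sum_{|i|=k}\varphi^\alpha(f_i)$ and define the \emph{pressure} by
\[
\gamma_V(\alpha)=\lim_k\frac1k\log Z_k(\alpha)\quad(V<\infty),\qquad
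\gamma_\infty(\alpha)=\lim_k\frac1k\log \E Z_k(\alpha).
\]
The first limit exists and is constant almost surely (see \cite{J1} or Section \ref{s7}). For similitudes it is the function $\gamma$ of \cite{BHS1}. The pressure is continuous and strictly decreasing. Let $\alpha_V$ be its zero, with $\alpha_V=2$ if there is no zero in $[0,2]$.

We say that there are \emph{no exact overlaps} if, almost surely, $f_i\ne f_j$ for distinct nodes $i,j$ of the same level. The uniform open set condition implies this.

\begin{theorem}\label{sets}
Let $V\in\{1,2,\dots,\infty\}$. Suppose that the family $\{f^n_m\}$ is non-degenerate and that there are no exact overlaps. Then almost surely
\[
\dim_HK(\tau)=\dim_BK(\tau)=\alpha_V .
\]
\end{theorem}

\subsection{IFSs in a Random Environment}

\begin{definition}\label{env}
An IFS in a random environment is an i.i.d.\ sequence $(\omega_i,g_i)_{i\in\mathbb Z}$ of countably valued pairs, where $g_i(x)=A_ix+b_i$ is an invertible affine map of $\R^2$, such that:
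\begin{enumerate}
\item $g_1$ maps the closed unit disc into itself, $\|A_1\|\le\kappa$ for a constant $\kappa<1$, and $\E\|A_1^{-1}\|^{a}<\infty$ for some $a>0$;
\item given $\omega_1$, the map $g_1$ takes finitely many values, and $H_0:=H(g_1\mid\omega_1)<\infty$;
\item the possible values of $g_1$ form a non-degenerate family.
\end{enumerate}
\end{definition}

Write $\omega=(\omega_i)_{i\ge1}$, $\omega^{(n)}=(\omega_{n+i})_{i\ge1}$, and
\[
w_n=(g_1,\dots,g_n),\qquad G_n=g_1\circ\dots\circ g_n,\qquad R_n=A_1\cdots A_n .
\]
Let $X=\lim G_n(0)$ and $X_n=G_n^{-1}(X)$. The fractal measure $\mu_\omega$ is the law of $X$ given $\omega$. Put
\[
h=\lim_n\frac1nH(G_n\mid\omega),\qquad \chi_j=-\lim_n\frac1n\log\sigma_j(R_n),
\]
and define the \emph{Lyapunov dimension} by
\[
\Lambda(h)=\min\Big\{2,\ \frac h{\chi_1},\ 1+\frac{h-\chi_1}{\chi_2}\Big\}.
\]

\begin{theorem}\label{measures}
For almost every $\omega$, the measure $\mu_\omega$ is exact dimensional with dimension $\Lambda(h)$.
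\end{theorem}

\subsection{Products of Random Matrices}

When $\omega$ is not fixed, the $A_i$ are i.i.d., strongly irreducible and proximal, with an exponential moment. We use the following classical results of Furstenberg, Oseledets and Guivarc'h; see \cite[Part A, Chapters II, III, VI]{BL} and \cite[Chapter 14]{BQ}. Directions are represented by unit vectors, whose signs never matter.

\smallskip\noindent(R1) We have $0<\chi_1<\chi_2$, and $-\frac1n\log|R_nv|\to\chi_1$ in probability, uniformly in unit vectors $v$. Also $\chi_1=-\E\log|A_1v|$ when $v$ is independent of $A_1$ and has the stationary law.

\smallskip\noindent(R2) Let $L_n$ be the major axis of the image of the unit disc under $R_n$. Almost surely $L_n$ converges to a direction $L$, with error at most $e^{-(\chi_2-\chi_1)n+o(n)}$. The law of $L$ has no atoms, and $L$ is parallel to $A_1L'$, where $L'$ is defined from the shifted sequence.

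\smallskip\noindent(R3) There is a stationary sequence of unit row vectors $\theta_i$, each a function of $(A_l)_{l\le i}$, with $\theta_{i+1}$ parallel to $\theta_iA_{i+1}$. We write $\theta=\theta_0$. For every unit vector $v$ and $r>0$ we have $\Pr(|\theta v|\le r)\le Cr^c$. Also $-\frac1n\log|\theta R_n|\to\chi_1$ almost surely.

\smallskip\noindent(R4) For large $n$, all unit vectors $u,v$, and either sign,
\[
\Pr\big(|u\cdot R_n^{\pm1}v|\le e^{-n}|R_n^{\pm1}v|\big)\le e^{-cn}.
\]

Using Markov's inequality, fix $C_0$ such that $\Pr(\|R_n^{-1}\|>e^{C_0n})\le e^{-n}$ for all $n$.

\begin{lemma}\label{generic}
$\sup_{\|D\|=1}\Pr(|D(X)\wedge L|\le r)\to0$ as $r\to0$. The same holds with $|\xi(X)|$ in place of $|D(X)\wedge L|$, where $\xi$ ranges over affine functions $\R^2\to\R$ of norm one.
\end{lemma}

\begin{proof}
The affine group acts linearly on $\R^3\otimes\R^2$, and the law of the line through $(1,X)\otimes L$ is stationary. Among subspaces of positive mass take those of least dimension, and among these take those of greatest mass. There are finitely many, and by stationarity every value of $g_1$ permutes them. So their union is $\Gamma$-invariant. But $\Gamma$ is transitive on the lines $(1,x)\otimes\ell$, whose closure is an irreducible variety spanning the space. Hence proper subspaces have mass zero. In particular $\Pr(D(X)\wedge L=0)=0$ if $D\neq0$, and uniformity follows by compactness. For the last statement take $D=(\xi,0)$.
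\end{proof}

\begin{lemma}\label{spread}
There is $c_1\in(0,1)$ such that for all large $k$ and all $D,E\in\Aff$ with $D\neq0$,
\[
\Pr\big(\|G_k^*D-E\|\le e^{-k}\|D\|\big)\le e^{-c_1k}.
\]
\end{lemma}

\begin{proof}
Let $\|D\|=1$ and $\zeta_n(D)=\log(\|R_n^{-1}\|/\|G_n^*D\|)$. Then $-C\le\zeta_n\le C+2\log\|R_n^{-1}\|$. Evaluating at the origin gives $\|G_n^*D\|\ge\|R_n^{-1}\|\,|D(G_n(0))\wedge L_n|$. So by Lemma \ref{generic} the $\zeta_n(D)$ are tight as $n\to\infty$, uniformly in $D$, and therefore $\sup_D\E\zeta_n(D)=o(n)$. Choose $n$ large, and then $t>0$ small, so that $\sup_D\E e^{t\zeta_n(D)}\le\kappa^{-tn/4}$.

Let $k'$ be a multiple of $n$, and split $w_{k'}$ into blocks of length $n$. Let $\Pi\ge\kappa^{-k'}$ be the product of the norms of the inverse linear parts of the blocks. Iterating the last bound and using Markov's inequality, we get $\|G_{k'}^*D\|\ge\kappa^{k'/2}\Pi\ge1$ outside an event of probability $e^{-ck'}$. The linear part of $G_{k'}^*D$ has norm at most $\kappa^{k'}\Pi$. So outside that event $G_{k'}^*D(x)=Bx+v$ with $|v|\ge\frac12$ and $\|B\|\le2\kappa^{k'/2}|v|$.

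Write $k=k'+k''$ with $k''=ak+O(1)$ and $a>0$ small. Let $R$ be the product of the last $k''$ matrices. The value of $G_k^*D$ at the origin is within $2\|R^{-1}\|\kappa^{k'/2}|v|$ of $R^{-1}v$, and $|R^{-1}v|\ge|v|$. Suppose that $\|R^{-1}\|\le e^{C_0k''}$. If $a$ is small enough, the event in the lemma then forces $|u\cdot R^{-1}v|\le e^{-k''}|R^{-1}v|$, where $u$ is a fixed unit vector orthogonal to $E(0)$. Since $R$ is independent of $v$, (R4) finishes the proof.
\end{proof}

\section{Observations in Gaussian Noise}\label{s3}

\subsection{Definitions and Basic Results}

Let $Y$ be a bounded random vector in $\R^d$, $d\le6$, and let $\cE$ be any further random variable. The \emph{observation of $Y$ at scale $s$} is $O_s=e^sY+\sN$. Its \emph{score} given $\cE$ is $S_s=\E(\sN\mid O_s,\cE)$. The moments of a score are bounded by those of $\sN$. We write $S^Z_s$ for the score given $(\cE,Z)$, and $\Psi_Y(s)=I(Y;O_s)$. The following facts are standard.

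\smallskip\noindent(G1) By the formula of Guo, Shamai and Verd\'u \cite{GSV},
\[
\frac d{ds}I(Y;O_s\mid\cE)=e^{2s}\,\E|Y-\E(Y\mid O_s,\cE)|^2=\E|\sN-S_s|^2=d-\E|S_s|^2 .
\]
Subtracting the same formula for $(\cE,Z)$ gives $\frac d{ds}I(Z;O_s\mid\cE)=\E|S_s^Z-S_s|^2$.

\smallskip\noindent(G2) If $\|T\|\le1$, then $O=Y+\sN$ can be \emph{degraded} to $O'=TY+\sN'$ by adding independent Gaussian noise to $TO$. This cannot increase information, and the scores satisfy $T^{\top}S'=\E(S\mid O',\cE)$. We couple the $O_s$ in this way. With (G1) it follows that
\begin{equation}\label{deficit}
I(Y;O_s\mid\cE)-I(Y;O_{s-m}\mid\cE)\le(d-c)m\quad\Longrightarrow\quad\E|S_s|^2\ge ce^{-2m}.
\end{equation}

\noindent(G3) $|I(Z;Y+\sN\mid\cE)-I(Z;Y'+\sN\mid\cE)|\le C\|Y-Y'\|_{L^2}$. Indeed, along the segment from $Y$ to $Y'$ a conditional differential entropy of the observation has derivative $\E[S\cdot(Y'-Y)]$, where $S$ is the current score.

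\smallskip\noindent(G4) $\Psi_Y(s)\le\frac12e^{2s}\E|Y-\E Y|^2$. Moreover $\Psi_Y(s)$ is within $O(1)$ of the entropy of the grid cube of diameter $e^{-s}$ containing $Y$. So if $Y$ has law $\eta$, then $\Psi_Y(s)\ge-\E\log\eta(B(Y,e^{-s}))-C$.

\subsection{Random Translations}

A random translation with entropy at many scales can be detected, provided that the translated variable is rough at those scales.

\begin{theorem}\label{growth}
Given $c_0,\gamma>0$ there are $\gamma',m_0>0$ with the following property. Let $P$ be an $\cE$-measurable linear map from a Euclidean space of dimension at most $6$ to $\R^d$, with $\|P\|\le2$. Let $b-a\ge m_0$, and suppose that
\[
\E(S_s\cdot Pz)^2\ge c_0|z|^2\qquad\text{for all $z$ and all $s\in[a,b]$.}
\]
Let $Z$ be bounded and independent of $(Y,\cE)$, with $\Psi_Z(b)-\Psi_Z(a)\ge\gamma(b-a)$. Then
\[
I\big(Z;\,e^b(Y+PZ)+\sN\mid\cE\big)\ge\gamma'(b-a).
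\]
\end{theorem}

\begin{proof}
Let $\lambda>0$ be small, $s\in[a,b]$ and $t=s+\log(1/\lambda)$. Put $\cS=e^tZ+\sN_0$ and
\[
W=e^t(Z-\E(Z\mid\cS))=\E(\sN_0\mid\cS)-\sN_0,\qquad y=PW .
\]
Then $W$ is sub-Gaussian with absolute constants, and $\E|W|^2=\Psi_Z'(t)$.

Let $O=e^s(Y+PZ)+\sN$ and $S=\E(\sN\mid O,\cE,\cS)=\psi(O)$, where the function $\psi$ depends on $\cE$ and $\cS$. If we also condition on $Z$ we obtain $S_s$. So by (G1) and orthogonality of projections,
\[
\tfrac d{ds}I(Z;O\mid\cE)\ge\E|S_s-S|^2=:\Delta^2 .
\]

The vector $O-\lambda y$ is a function of $(Y,\cE,\sN,\cS)$, and $W$ has mean zero given these variables. Translating the Gaussian $\sN$ therefore gives
\[
0=\E[\psi(O-\lambda y)\cdot y]=\E\big[(S\cdot y)\exp(-\lambda y\cdot\sN-\lambda^2|y|^2/2)\big].
\]
Expanding the exponential in $L^2$, and conditioning on $(O,\cE,\cS,Z)$, we obtain
\[
\E[S\cdot y]=\lambda\,\E[(S\cdot y)(S_s\cdot y)]+O(\lambda^2).
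\]
Replacing $S$ by $S_s$ changes each side by $O(\Delta)$. Now $\E[S_s\cdot y]=0$, and $\E(S_s\cdot y)^2\ge c_0\E|W|^2$ by independence. Hence $C\Delta\ge\lambda c_0\Psi'_Z(t)-C\lambda^2$.

Fix $\lambda$ with $C\lambda\le c_0\gamma/4$. Since $0\le\Psi_Z'\le6$, the mean of $\Psi'_Z(t)$ over $s\in[a,b]$ is at least $\gamma/2$ when $m_0$ is large. So the mean of $\Delta$, and hence of $\Delta^2$, is bounded below.
\end{proof}

\section{Information and Dimension}\label{s4}

Let $Y_1=\theta X$ and $Y_2=X$, and recall that $\theta$ is independent of $(\omega_i,g_i)_{i\ge1}$. Define
\[
\beta_j=I(g_1;Y_j\mid\theta,\omega),\qquad d_1=\frac{\beta_1}{\chi_1},\qquad d_2=d_1+\frac{\beta_2-\beta_1}{\chi_2}.
\]
The chain rule and stationarity give
\begin{equation}\label{chain}
I(w_n;Y_j\mid\theta,\omega)=I(G_n;Y_j\mid\theta,\omega)=n\beta_j .
\end{equation}
In particular $\beta_1\le\beta_2\le h$.

\subsection{Entropy Between Two Scales}

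For a matrix $T$ with two columns put $\Phi(T)=I(X;TX+\sN\mid\omega)$ and $F(T)=I(g_1;TX+\sN\mid\omega)$. By the chain rule,
\begin{equation}\label{series}
\Phi(T)=\sum_{k<n}\E F(TR_k)+\E\Phi(TR_n)=\sum_{k\ge0}\E F(TR_k).
\end{equation}
Let $\Phi_1(s)=\E\Phi(e^s\theta)$ and $\Phi_2(s)=\Phi(e^s\,\mathrm{id})$.

\begin{theorem}\label{window}
For $j=1,2$ we have $\Phi_j(s+m)-\Phi_j(s)=d_jm+o(m)$ as $m\to\infty$, uniformly in $s\ge0$. In particular, by \textup{(G4)}, $d_1\le1$ and $d_2\le d_1+1$.
\end{theorem}

\begin{proof}
Let $B_k=A_{1-k}\cdots A_0$. Put $T_k=e^s\theta_{-k}B_k$ if $j=1$, and $T_k=e^sB_k$ if $j=2$. By (\ref{series}) and stationarity, $\Phi_j(s)=\sum_k\E F(T_k)$. With time reversed in this way, $T_{k+1}$ is obtained from $T_k$ by multiplying on the left by a scalar or matrix of norm at most $\kappa$. So by (G2) the sequence $F(T_k)$ decreases. If $n_s(y)$ is the number of $k$ with $F(T_k)>y$, then
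\begin{equation}\label{levels}
\Phi_j(s+m)-\Phi_j(s)=\E\int_0^{\beta_2}\big(n_{s+m}(y)-n_s(y)\big)\,dy,
\end{equation}
and, again by (G2), the integrand lies between $0$ and $\lceil m/\log\kappa^{-1}\rceil$.

Let $k_i(t)$ be the first $k$ with $\sigma_i(B_k)\le e^{-t}$. The increments of $-\log\sigma_i(B_k)$ lie between $\log\kappa^{-1}$ and the i.i.d.\ integrable variables $\log\|A_{-k}^{-1}\|$. So the overshoots are tight, uniformly in $t\ge0$. Applying (R1) after this stopping time, and using determinants for $\sigma_2$, we get
\[
k_i(t+m)-k_i(t)=m/\chi_i+o(m)
\]
in probability, uniformly in $t\ge0$. Also, at $k=k_i(t)$ the vector $\theta_{-k}$ is independent of $B_k$. So $\sigma_1(B_k)/|\theta_{-k}B_k|$ is tight there, by (R3).

For a fixed row vector $u$ let $f(u)=I(g_1;uX\mid\omega)$, so that $\E f(\theta)=\beta_1$. As $t\to\infty$ we have $F(e^tu)\to f(u)$ and $F(e^t\mathrm{id})\to\beta_2$. Since $\theta_{-k}B_k$ is parallel to $\theta$, (G2) and (G4) give
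\[
F(e^s|\theta_{-k}B_k|\,\theta)\le F(T_k)\le e^{2s}\sigma_1(B_k)^2 .
\]
If $j=1$ then $F(T_k)\le f(\theta)$. If $j=2$ then
\[
F(e^s\sigma_2(B_k)\,\mathrm{id})\le F(T_k)\le f(\theta)+e^{2s}|\det B_k|^2/|\theta_{-k}B_k|^2 .
\]
For the last inequality reveal $\theta X$ first, and note that $B_k$ multiplies lengths in $\ker\theta$ by $|\det B_k|/|\theta_{-k}B_k|$.

It follows that for each $\eps>0$ there is $U$ such that, for each $s\geq0$, with probability at least $1-\eps$,
\[
k_i(s-U)\le n_s(y)\le k_i(s+U).
\]
This holds with $i=1$ for $\eps<y<f(\theta)-\eps$ and, if $j=2$, with $i=2$ for $f(\theta)+\eps<y<\beta_2-\eps$. Substitute in (\ref{levels}). The exceptional events and values of $y$ contribute $O(\eps m)$.
\end{proof}

\subsection{Recovering the Address from the Point}

For an estimate $\hat Y$ of $Y_j$ define the errors
\[
e_1(i)=|Y_1-\hat Y|/|\theta R_i|,\qquad e_2(i)=|R_i^{-1}(Y_2-\hat Y)| .
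\]
Both increase with $i$.

\begin{lemma}\label{decode}
Let $j\in\{1,2\}$ and $\eps>0$. There are $\rho>0$ and a non-negative stationary ergodic sequence $(\psi_i)$, of mean at most $H_0-\beta_j+\eps$, with the following property. For any estimate $\hat Y$ there are probability vectors $q_i$, depending only on $\hat Y,w_{i-1},\theta,\omega$ and independent auxiliary noise, such that $-\log q_i(g_i)\le\psi_i$ whenever $e_j(i)\le\rho$.
\end{lemma}

\begin{proof}
Choose $t$ with $H(g_1\mid e^tY_j+\sN,\theta,\omega)\le H_0-\beta_j+\eps/2$. Let $q(\cdot\mid y,\theta,\omega)$ be the conditional law of $g_1$ when the observation is $y$. Since $|Y_j|\le1$, the function $\log q$ is $2e^t$-Lipschitz in $y$. Let $\psi_1=\eps/2-\log q(g_1\mid e^tY_j+\sN_1,\theta,\omega)$, and define $\psi_i$ by shifting, with independent noises $\sN_i$. From $\hat Y$ and $w_{i-1}$ we can compute the shifted variable, $\theta_{i-1}X_{i-1}$ or $X_{i-1}$, with error $e_j(i-1)$. Insert this estimate in $q$ to obtain $q_i$, and take $\rho=\eps e^{-2t}/4$.
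\end{proof}

\begin{theorem}\label{mass}
For $s\in\mathbb N\log2$ let $Q_s$ be the dyadic square of side $e^{-s}$ containing $X$. Almost surely, uniformly in $r\ge0$,
\[
-\log(G_r\mu_{\omega^{(r)}})(Q_s)\ge\Big(\frac s{\chi_1}-r\Big)_+\beta_1+\Big(\frac s{\chi_2}-r\Big)_+(\beta_2-\beta_1)-o(s).
\]
In particular the lower Hausdorff dimension of $\mu_\omega$ is at least $d_2$.
\end{theorem}

\begin{proof}
Let $n_j=\lfloor s/(\chi_j+\eps)\rfloor$, and estimate $Y_j$ using the centre of $Q_s$. Then $e_j(n_j)\to0$ almost surely. Use Lemma \ref{decode} with $j=2$ for $i\le n_2$ and with $j=1$ for $n_2<i\le n_1$. For $r\le n_1$ put
\[
q=\prod_{r<i\le n_1}q_i(g_i),\qquad p=\prod_{r<i\le n_1}\Pr(g_i\mid\omega),\qquad m=(G_r\mu_{\omega^{(r)}})(Q_s).
\]
Given $\theta,\omega,w_r$ and the noise, the sum of $mq$ over all squares and all words is one. So $\Pr(p<e^{-\eps s}mq)\le e^{-\eps s}$. By the Borel--Cantelli lemma, $-\log m\ge\log q-\log p-\eps s$ for all large $s$ and all $r\le n_1$. Apply the ergodic theorem and let $\eps\to0$. The last statement is the case $r=0$, together with Billingsley's lemma.
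\end{proof}

The variables $-\frac1\ell\log\Pr(w_\ell\mid\omega)$ are uniformly integrable. So on an event of probability $o(1)$ the whole word $w_\ell$ can be encoded at expected cost $o(\ell)$. This gives a \emph{list principle}: if a function of $(w_\ell,\theta,\omega)$ lies with probability $1-o(1)$ in a known list of $K$ candidates, then its entropy given the list, $\theta$ and $\omega$ is at most $\log K+o(\ell)$.

\begin{corollary}\label{little}
Let $\ell\to\infty$, and let $\hat Y$ be a discrete estimate of $Y_j$ such that $e_j(\ell-\lfloor\sqrt\ell\rfloor)\to0$ in probability. Let $\cD$ be a function of $w_\ell,\theta,\omega$ and independent randomness. Then, conditioning throughout on $(\theta,\omega)$,
\[
I(w_\ell;Y_j\mid\cD)\le I(w_\ell;\hat Y\mid\cD)+H(\hat Y\mid Y_j)+o(\ell).
\]
\end{corollary}

\begin{proof}
Lemma \ref{decode} and the preceding remark give $H(w_\ell\mid\hat Y)\le\ell(H_0-\beta_j)+o(\ell)$. By (\ref{chain}), $H(w_\ell\mid Y_j,\hat Y)\ge\ell(H_0-\beta_j)-H(\hat Y\mid Y_j)$. Hence
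\[
I(w_\ell;Y_j\mid\hat Y,\cD)\le I(w_\ell;Y_j\mid\hat Y)\le H(\hat Y\mid Y_j)+o(\ell),
\]
and the chain rule finishes the proof.
\end{proof}

\subsection{Roughness at Every Scale}

Let $S_s$ be the score of $X$ given $\omega$. By Theorem \ref{window} and (\ref{deficit}),
\begin{equation}\label{rough}
d_2<2\quad\Longrightarrow\quad\liminf_{s\to\infty}\E|S_s|^2>0 .
\end{equation}

\begin{lemma}\label{rough2}
If $d_2<2$, then $\E(S_s\cdot D(X))^2\ge c\|D\|^2$ for all large $s$ and all $D\in\Aff$.
\end{lemma}

\begin{proof}
Let $|D|_s=\|S_s\cdot D(X)\|_{L^2}$. At a large scale, $D(X)$ is within $o(1)$ in $L^4$ of a function of the observation. So (G2) gives $|D|_{s-t}\le e^t|D|_s+o(1)$ for bounded $t\ge0$.

If the lemma fails, then by compactness $|D|_{s_l}\to0$ for some $D\ne0$ and some $s_l\to\infty$. Fix $r$. By (G1), $\int\E|S_s^{w_r}-S_s|^2ds\le rH_0$. So after decreasing each $s_l$ by at most $1$ we have $\|S^{w_r}_{s_l}\cdot D(X)\|_{L^2}\to0$. Condition on one value of $(\omega_i,g_i)_{1\le i\le r}$, with product $g$ and linear part $A$. Degrading by $T=e^{-t}A^{-1}$ turns the observation into an observation of $X_r$ at scale $s_l-t$. By (G2), $|g^*D|_{s_l-t}\to0$ for every large $t$.

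The span of all the fields $g^*D$ is $\Gamma$-invariant. It contains a non-zero constant field because $\Gamma$ contains the translations, and hence it contains all constant fields. So $\E|S_{s_l-t}|^2\to0$ for some $t$, contradicting (\ref{rough}).
\end{proof}

\begin{lemma}\label{rough1}
Suppose that $d_1<1$ and $b<\chi_2$. There are $c,m>0$ such that the following holds for all large $k$, all unit row vectors $u$ and all $s\in[m,bk]$. The score $S$ of $uX$ at scale $s$, given $(w_k,\omega)$, satisfies $\E\big(S\,\xi(G_k(0))\big)^2\ge c|\xi|^2$ for every affine function $\xi:\R^2\to\R$.
\end{lemma}

\begin{proof}
Write $u=\lambda\theta+\lambda'L_k^\perp$. Given $\eps>0$, by (R2) and (R3) there is $U$ such that $|\log|\lambda||\le U$ and $|\lambda'|\le U$ with probability at least $1-\eps$, for all $u$ and all large $k$. On this event $|uR_k-\lambda\theta R_k|\le U\sigma_2(R_k)$, and $e^{bk}\sigma_2(R_k)\to0$ almost surely. Hence (G1), (G3) and (\ref{series}) give
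\begin{align*}
\E[\Phi(e^suR_k)-\Phi(e^{s-m}uR_k)]
&\le\E[\Phi(e^s\theta R_k)-\Phi(e^{s-m}\theta R_k)]+2U+\eps m+o(1)\\
&\le\Phi_1(s)-\Phi_1(s-m)+2U+\eps m+o(1).
\end{align*}
Take $\eps$ small and then $m$ large. Theorem \ref{window} and (\ref{deficit}) give $\E S^2\ge c$. Since $\E S^4\le3$ and $G_k(0)\to X$, Lemma \ref{generic} finishes the proof.
\end{proof}

\begin{lemma}\label{Ldet}
If $d_1=1$ and $d_2<2$, then $L$ is almost surely a function of $(X,\omega)$.
\end{lemma}

\begin{proof}
Let $\Pi=\E(LL^\top\mid X,\omega)$. It is invertible exactly when the conditional law of $L$ is not a point mass. This event contains its own preimage under the shift, so by ergodicity its probability is $0$ or $1$. Suppose that it is $1$.

Fix $\chi_1<a<b<\chi_2$. Since $\beta_1=\chi_1$, Theorem \ref{window} and (\ref{series}) give
\[
\E\Phi(e^{bn}R_n)\ge\E\Phi(e^{bn}\theta R_n)\ge\Phi_1(bn)-n\beta_1=(b-\chi_1)n-o(n).
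\]
By (G4), $\E\Phi(e^{an}R_n)\le(a-\chi_1)n+o(n)$. From now on let expectations include an average over $s\in[an,bn]$. Then (G1) gives $\E|\sN-S_s^{w_n}|^2\ge1-o(1)$. The component along $L_n^\perp$ contributes at most $\E\min\{1,e^{2bn}\sigma_2(R_n)^2\}=o(1)$. The component along $L_n$ contributes $1-\E(S_s^{w_n}\cdot L_n)^2$. So $\E(S_s^{w_n}\cdot L_n)^2\to0$.

Let $\hat L$ be $L_n$ rounded to a fixed finite $\eps$-net. Taking conditional expectations gives $\E(S_s^{\hat L}\cdot\hat L)^2\le C\eps^2+o(1)$. By (G1), $\E|S_s^{\hat L}-S_s|^2\le H(\hat L)/((b-a)n)\to0$. As $\eps$ is arbitrary, $\E[S_s^\top\Pi S_s]=\E(S_s\cdot L)^2\to0$. Since $\Pi$ is positive definite and $S_s$ has bounded fourth moment, $\E|S_s|^2\to0$. This contradicts (\ref{rough}).
\end{proof}

\section{Detecting Small Perturbations}\label{s5}

The next theorem makes no assumption on the distances between the values of $Z$. It takes the place of a separation condition.

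\begin{theorem}\label{key}
Suppose that $d_2<2$. There are $c_2,C_2>0$ such that the following holds for all large $k$. Let $Z$ be a finitely valued random element of $\Aff$, independent of the sequence $(\omega_i,g_i)$, with law $p$ and with $\|Z\|\le e^{-C_2k}$. Then
\[
c_2\,\E\min\{-\log p(Z),k\}\le I\big(Z;X+Z(X)\mid w_k,\omega\big)+e^{-k/2}(1+H(Z)).
\]
\end{theorem}

The difficulty is that the entropy of $Z$ may be spread very thinly over a vast number of scales, so that Theorem \ref{growth} does not apply. We treat each range of $k$ scales separately, and add enough conjugated copies of $Z$ to give that range entropy of order $k$.

\begin{proof}
\emph{Step 1: separating the scales.} For $j\ge0$ put
\[
t_j=(C_2-1+j)k,\qquad r_j=e^{-t_j},\qquad b_j=t_j+(C_0+4)k .
\]
Let $\eta_j$ be the law of $Z$ given $\cS_j=e^{t_j}Z+\sN_j$, and let $\bar z_j$ be its mean. Let $O_s$ be the observation of $X+Z(X)$. Computing with $Z$ distributed according to $\eta_j$, define the following functions of $\cS_j$:
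\begin{gather*}
x_j=\E_{\eta_j}\min\{-\log\eta_j(B(Z,r_{j+1})),k\},\qquad v_j=r_j^{-2}\,\E_{\eta_j}\|Z-\bar z_j\|^2,\\
\Delta_j=I_{\eta_j}(Z;O_{b_j}\mid w_k,\omega).
\end{gather*}
We claim that
\begin{gather}
\sum_j\E x_j\ge c\,\E\min\{-\log p(Z),k\},\qquad \sum_j\E v_j\le e^2H(Z),\label{sum1}\\
\sum_j\E\Delta_j\le C\,I(Z;X+Z(X)\mid w_k,\omega)+Ce^{-2k}H(Z).\label{sum2}
\end{gather}

Let $y_j=\log[p(B(Z,r_j))/p(B(Z,r_{j+1}))]$, so that $\sum_jy_j=-\log p(Z)$. If $|\sN_j|\le1$, the Gaussian likelihood on $B(Z,r_j)$ is at least $e^{-2}$ times its maximum. In that case
\[
-\log\eta_j(B(Z,r_{j+1}))\ge\log\big(1+e^{-2}(e^{y_j}-1)\big)\ge e^{-2}y_j .
\]
Since $\sum_j\min\{y_j,k\}\ge\min\{\sum_jy_j,k\}$, the first inequality follows.

By (G1), $\E v_j=\Psi_Z'(t_j)\le e^2\Psi_Z'(t)$ for $t\in[t_j-1,t_j]$, and $\Psi_Z\le H(Z)$. This gives the second inequality. Note also that $\E v_j\le6$.

For the third, the chain rule gives
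\[
\E\Delta_j\le I(Z;O_{t_j-k}\mid\cS_j,w_k,\omega)+I(Z;O_{b_j}\mid O_{t_j-k},w_k,\omega).
\]
The first term can only increase if $X$ is revealed, so it is at most $Ce^{-2k}\E v_j$ by (G4). The second is the increment of $I(Z;O_s\mid w_k,\omega)$ over $[t_j-k,b_j]$, and these intervals have bounded overlap. This proves (\ref{sum2}).

It now suffices to show, for each $j$ and each value of $\cS_j$, that
\begin{equation}\label{goal}
c\,x_j\le\Delta_j+e^{-k}v_j+Ce^{-t_j/2+(C_0+2)k}\sqrt{v_j}.
\end{equation}
Indeed, if $C_2$ is large then the expectations of the last terms sum to at most $e^{-k}$. So fix $j$ and $\cS_j$, and write $\eta,\bar z,x,v$ without subscripts. We may assume that $x>0$ and $v\le e^kx$.

\smallskip
\emph{Step 2: passing to translations.} Let $\bar B$ be the linear part of $\bar z$, and put $Z'=(\mathrm{id}+\bar B)^{-1}(Z-\bar z)$. Then
\[
X+Z(X)=(\mathrm{id}+\bar z)\circ G_k\big(X_k+(G_k^*Z')(X_k)\big).
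\]
Let $U$ have the law of $G_k$ conditioned on $\|R_k^{-1}\|\le e^{C_0k}$, an event of probability at least $\frac12$. Take $U$, $Z$ and $(X,\omega)$ independent, and put $D=U^*Z'$ and $s=t_j+3k$. By (G2),
\[
I\big(Z;\,e^{s+1}(X+D(X))+\sN\mid U,\omega\big)\le2\Delta_j .
\]

Let $\tilde O=e^{s/2}X+\tilde\sN$, and let $\tilde X$ be the point of the unit disc nearest to $e^{-s/2}\tilde O$. Put $\cE=(\omega,\tilde O)$ and
\[
\Delta'=I\big(Z;\,e^s(X+D(\tilde X))+\sN\mid U,\cE\big).
\]
We compare the two quantities using (G3). First replace $D(\tilde X)$ by $D(X)$. Next, as $\tilde O$ is independent of $Z$, regard it as a second observation, and replace it by $e^{s/2}(X+D(X))+\tilde\sN$. Each replacement costs at most $Ce^{s/2}\|D\|_{L^2}$. The two resulting observations of $X+D(X)$ are equivalent to a single one at a scale below $s+1$. Since $\|D\|_{L^2}\le Ce^{C_0k}r_j\sqrt v$, we obtain
\begin{equation}\label{linear}
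\Delta'\le2\Delta_j+Ce^{-t_j/2+(C_0+2)k}\sqrt v .
\end{equation}

\smallskip
\emph{Step 3: adding conjugated copies.} Let $J=\lceil k/x\rceil\le2k/x$. Take independent copies $(Z_i,U_i,D_i)$, $1\le i\le J$, and put $\Sigma=\sum_iD_i$ and $\mathbf U=(U_i)$. The information about independent variables is at most the sum of the informations about each one given all the others. Given $\cE$ and the others, their contribution is a known translation. Therefore
\begin{equation}\label{KV}
I\big(\Sigma;\,e^s(X+\Sigma(\tilde X))+\sN\mid\mathbf U,\cE\big)\le J\Delta' .
\end{equation}
This is a form of the inequality of Kaimanovich and Vershik \cite{KV}.

We bound the left side from below. Let $\Psi_\Sigma$ refer to the law of $\Sigma$ given $\mathbf U$. That law has variance at most $CJe^{2C_0k}r_j^2v\le Cke^{(2C_0+1)k}r_j^2$. So by (G4), $\Psi_\Sigma(a)\le1$ for $a=t_j-(C_0+1)k$.

To estimate $\Psi_\Sigma(s)$ we count collisions, as in the leftover hash lemma \cite{ILL}. Let $\Sigma^\circ$ be formed from fresh copies $Z_i^\circ$ and the same $\mathbf U$. Suppose that $\|Z_i-Z_i^\circ\|>r_{j+1}$ for some $i$. Then Lemma \ref{spread}, applied to $U_i$ with everything else fixed, shows that $\|\Sigma-\Sigma^\circ\|\le e^{-s}$ has probability at most $2e^{-c_1k}$. Hence
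\[
\Pr\big(\|\Sigma-\Sigma^\circ\|\le e^{-s}\mid Z_1,\dots,Z_J\big)\le e^{-T}+2e^{-c_1k},
\]
where $T=\sum_i\min\{-\log\eta(B(Z_i,r_{j+1})),k\}$. The terms of $T$ are independent, lie in $[0,k]$ and have mean $x$. So $\E e^{-T/k}\le(1-x/(2k))^J\le e^{-1/2}$, which gives $\E\min\{T,k\}\ge k/3$. By (G4) and Jensen's inequality,
\[
\E\Psi_\Sigma(s)\ge\E\min\{T,c_1k\}-C\ge c_1k/3-C .
\]
Now $s-a=(C_0+4)k$ and $0\le\Psi_\Sigma'\le6$. It follows that $\Psi_\Sigma(s)-\Psi_\Sigma(a)\ge c_1k/6$ for a set of $\mathbf U$ of probability at least $c$.

For these $\mathbf U$ apply Theorem \ref{growth} on $[a,s]$, with $Y=X$ and with $P$ equal to evaluation at $\tilde X$. Its hypothesis follows from Lemma \ref{rough2}. Indeed, the score given $\omega$ is a conditional expectation of the score given $\cE$, and both $X$ and $\tilde X$ are within $o(1)$ in $L^4$ of a function of the observation. So the left side of (\ref{KV}) is at least $ck$, and $\Delta'\ge cx/2$. With (\ref{linear}) this proves (\ref{goal}).
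\end{proof}

\section{Proof of Theorem \ref{measures}}\label{s6}

In this section all entropies and informations are conditional on $(\theta,\omega)$. We will show that
\begin{equation}\label{betas}
\beta_1=\min\{h,\chi_1\},\qquad\beta_2=\min\{h,\chi_1+\chi_2\}.
\end{equation}

Give the affine group a left invariant Riemannian metric. For $t\ge0$ choose a maximal $ce^{-t}$-separated set, and let $\cC_t(g)$ be a point of this set nearest to $g$. We take $c$ so small that $\|\cC_t(g)^{-1}g-\mathrm{id}\|\le e^{-t}$.

Let $k=\lfloor\delta n\rfloor$ with $\delta>0$ fixed, and let $t\ge C_2k$. Put $\cC=\cC_t(G_n)$ and $\cD=(\cC,g_{n+1},\dots,g_{n+k})$. If $d_2<2$, then
\begin{equation}\label{implication}
I(w_{n+k};X\mid\cD)=o(n)\quad\Longrightarrow\quad H(G_n\mid\cC)=o(n).
\end{equation}
To see this, condition on $\cC$ and $\omega_1,\dots,\omega_n$. Apply Theorem \ref{key} to $Z=\cC^{-1}G_n-\mathrm{id}$ and the sequence shifted by $n$, noting that $X=\cC(X_n+Z(X_n))$. It shows that $-\frac1n\log\Pr(G_n\mid\cC,\omega)\to0$ in probability. These variables are bounded by $-\frac1n\log\Pr(w_n\mid\omega)$, so they also converge in mean.

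\subsection{Superexponential Scales}

We first show that there is $C_3$ such that
\begin{equation}\label{sep}
d_2<2\quad\Longrightarrow\quad H(G_n\mid\cC_{C_3n}(G_n))=o(n).
\end{equation}
Take $k=n$ and $t=C_3n$, with $C_3>\max\{C_2,2\chi_2\}$. Let $\hat Y$ be $X$ rounded to a grid of mesh $e^{-t}$. Up to boundedly many choices, $\hat Y$ is determined by $\cC(X_n)$, which is independent of $w_{2n}$ given $(\cD,\omega)$. So $I(w_{2n};\hat Y\mid\cD)=O(1)$. Corollary \ref{little} and (\ref{implication}) give (\ref{sep}).

\subsection{Projections}

Suppose that $d_1<1$, so that $d_2<2$. We assume that $\beta_1<h$ and derive a contradiction. Regard the affine function $\xi=\theta G_n$ as a point of $\R^3$, and let $\Psi(t)=I(\xi;e^t\xi+\sN)$.

\emph{The entropy of $\xi$.} Call a word of length $n$ typical if its probability given $\omega$ is at least $e^{-(H_0+1)n}$ and if $\|R_n^{-1}\|\le e^{C_0n}$. Put $C_4=C_3+C_0+1$ and take $C_5$ large. By (R3) and a union bound over pairs of typical words, with probability $1-o(1)$ their products satisfy
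\[
|\theta G-\theta G'|\le e^{-C_5n}\quad\Longrightarrow\quad\|G-G'\|\le e^{-C_4n}.
\]
Thus, with probability $1-o(1)$, the cube of diameter $e^{-C_5n}$ containing $\xi$ determines $\cC_{C_3n}(G_n)$ up to boundedly many choices. The list principle, (G4) and (\ref{sep}) give
\[
\Psi(C_5n)\ge nh-o(n).
\]
On the other hand, $\xi$ is within $e^{-\chi_1n+o(n)}$ of the constant function $\theta X$. So by (G4) and Theorem \ref{window},
\[
\Psi((\chi_1+\eps)n)\le\Phi_1(\chi_1n)+3\eps n+o(n)=(\beta_1+3\eps)n+o(n).
\]
Fix $\eps=(h-\beta_1)/6$. For each small $\delta>0$ and all large $n$ there is therefore $t\in[(\chi_1+\eps)n,C_5n]$ with
\begin{equation}\label{dense}
\Psi(t+\delta n)-\Psi(t)\ge c\delta n .
\end{equation}

Fix $\chi_1<\chi'<b<\chi_2$ and put $k=\lfloor(t-\chi_1n)/\chi'\rfloor$, which is comparable with $n$. We take $\delta$ so small that, for any $t$ in the above range,
\[
t-\chi_1n+2\delta n\le bk\qquad\text{and}\qquad e^{2\delta n}\kappa^k\le1 .
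\]
Let $\cS=e^t\xi+\sN_0$ and $\cD=(\cS,g_{n+1},\dots,g_{n+k})$. Write $\bar\xi=\E(\xi\mid\cS,\theta,\omega)$ and $Z=\xi-\bar\xi$. Then $\|Z\|_{L^2}\le Ce^{-t}$ and
\[
\theta X=\bar\xi(X_n)+Z(X_n).
\]

\emph{An upper bound.} Let $\hat Y$ be $\theta X$ rounded to a grid of mesh $e^{-t}$. It differs from the rounding of $\bar\xi(X_n)$ by a number of grid steps with bounded second moment, and so with bounded entropy. Also $\bar\xi(X_n)$ is independent of $w_{n+k}$ given $(\cD,\theta,\omega)$. Thus $I(w_{n+k};\hat Y\mid\cD)=O(1)$. Since $t-\chi_1(n+k)\ge cn$, Corollary \ref{little} gives
\begin{equation}\label{small}
I(w_{n+k};\theta X\mid\cD)=o(n).
\end{equation}

\emph{A lower bound.} Condition on $(\cS,\theta,\omega_1,\dots,\omega_n)$. By (\ref{dense}), the mean of $\Psi_Z(t+\delta n)-\Psi_Z(t)$ is at least $c\delta n-C$. So this increment is at least $c\delta n/2$ with probability bounded below. With probability $1-o(1)$ the linear part of $\bar\xi$ has norm $e^{-\chi_1n+o(n)}$.

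When both events occur, apply Theorem \ref{growth} on $[t,t+\delta n]$. Take $Y=\bar\xi(X_n)$ and $\cE=(g_{n+1},\dots,g_{n+k},\omega^{(n)})$, and let $P$ be evaluation at $g_{n+1}\circ\dots\circ g_{n+k}(0)$. After rescaling, the hypothesis is Lemma \ref{rough1}. Averaging, we get
\[
I\big(Z;\,e^{t+\delta n}(\bar\xi(X_n)+PZ)+\sN\mid\cD\big)\ge cn .
\]
By (G3), replacing $PZ$ by $Z(X_n)$ costs at most $Ce^{\delta n}\kappa^k=o(1)$. This contradicts (\ref{small}). So $d_1<1$ implies $\beta_1=\beta_2=h$.

\subsection{The Transverse Direction}

Suppose that $d_1=1$ and $d_2<2$. By Lemma \ref{Ldet} we can construct from $(X,\omega)$ an affine map $E_\ell$ which takes the unit disc to the ellipse with centre $X$, major axis $L$ and semi-axes $e^{-\chi_1\ell}$ and $e^{-\chi_2\ell}$. By (R2), $E_\ell^{-1}G_\ell$ and its inverse have norm $e^{o(\ell)}$. The set of maps with $\|g\|,\|g^{-1}\|\le r$ has Haar measure at most $Cr^C$. So volume counting and the list principle give
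\begin{equation}\label{frames}
H(\cC_t(\tilde G)\mid X)\le6t+o(\ell)
\end{equation}
whenever $\tilde G$ is a function of $w_\ell$ which is within a bounded distance of $G_\ell$ with probability $1-o(1)$.

Fix $\eps>0$. Take $t=\eps n$, $\delta<\eps/(C_2+C_0)$ and $\ell=n+k$, with $k,\cC,\cD$ as in (\ref{implication}). The map $\tilde G=\cC\circ g_{n+1}\circ\dots\circ g_\ell$ is within $o(1)$ of $G_\ell$ with probability $1-o(1)$. Put $\hat Y=\cC_0(\tilde G)(0)$. This is a function of $\cD$, the error $e_2(\ell)$ is bounded in probability, and $H(\hat Y\mid X)=o(n)$ by (\ref{frames}). Corollary \ref{little} and (\ref{implication}) now give $H(G_n\mid\cC)=o(n)$. By (\ref{chain}) and (\ref{frames}),
\[
nh\le H(G_n)\le I(G_n;X)+H(\cC\mid X)+H(G_n\mid\cC)\le(\beta_2+6\eps)n+o(n).
\]
Hence $\beta_2=h$. In the remaining case $d_1=1$ and $d_2=2$, so that $\beta_2=\chi_1+\chi_2\le h$. This proves (\ref{betas}).

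\subsection{Completion of the Proof}

By (\ref{betas}) we have $d_2=\Lambda(h)$, and Theorem \ref{mass} gives the lower bound for the dimension.

The upper bound is the usual one. By Kingman's theorem $-\frac1n\log\Pr(G_n\mid\omega)\to h$ almost surely. So for all large $n$ the point $X$ lies in one of $e^{(h+\eps)n}$ ellipses, determined by $\omega$, with semi-axes $e^{-(\chi_j-\eps)n}$. Cover each ellipse by one disc of the larger radius, or by $Ce^{(\chi_2-\chi_1)n}$ discs of the smaller radius. This shows that $\mu_\omega$ is carried by a set of packing dimension at most $\Lambda(h)$. The two bounds together give exact dimensionality. \qed

\section{Fractal Dimensions: Proof of Theorem \ref{sets}}\label{s7}

After a change of scale every $f^n_m$ maps the unit disc into itself.

For $V<\infty$ we use \emph{necks}, as in \cite{BHS2} and \cite{J1}; the idea is credited in \cite{FHH} to Scealy. Call a level a neck if all $MV$ screens chosen there equal $1$. The necks cut the levels into i.i.d.\ \emph{units} of geometrically distributed length, and at the start of a unit every node lies on screen $1$. For $V=\infty$ a unit is a single level.

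Let $Z_{(k)}(\alpha)$ be the value of $Z_\bullet(\alpha)$ after $k$ units. Since $\varphi^\alpha$ is submultiplicative, the pressure exists by the theorems of Kingman and Fekete. Moreover, if $\gamma_V(\alpha)>0$, then
\begin{equation}\label{positive}
\E\log Z_{(k)}(\alpha)\ge k\gamma_V(\alpha)\ \ (V<\infty),\qquad\log\E Z_{(k)}(\alpha)\ge k\gamma_\infty(\alpha).
\end{equation}

\subsection{The Upper Bound}

If $\alpha_V<\alpha<2$, then the sum of $\varphi^\alpha(f_i)$ over all nodes is almost surely finite. Given $r>0$, stop each branch when $\sigma_{\lceil\alpha\rceil}$ first falls below $r$. The piece of $K(\tau)$ belonging to a stopped node $i$ can be covered by $Cr^{-\alpha}\varphi^\alpha(f_i)$ discs of radius $r$. So the upper box dimension is at most $\alpha_V$.

\subsection{$V$-Variable Fractals ($V<\infty$)}

Fix $0<\alpha<\alpha_V$ and large integers $k,l$. Let $\omega_1$ record the first $k+l$ units. Given $\omega_1$, choose a branch $i$ through the first $k$ units with probability $\varphi^\alpha(f_i)/Z_{(k)}(\alpha)$. Continue it through the next $l$ units by choosing children uniformly. Let $g_1$ be the resulting map, and write $A_1=A'A''$ for the corresponding independent factors of its linear part.

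Repeating this with successive groups of $k+l$ units gives an IFS in a random environment. It is non-degenerate because every composition of $k+l$ of the maps $f^n_m$ is a possible value of $g_1$, and these generate a subgroup of finite index. The measure $\mu_\omega$ is supported on $K(\tau)$. As there are no exact overlaps,
\begin{equation}\label{entropy}
h=H(g_1\mid\omega_1)\ge\E\log Z_{(k)}(\alpha)-\E\log\varphi^\alpha(A').
\end{equation}

By (R4), for any unit vector $v$ we have $|A'A''v|\ge e^{-l}\|A'\|\,|A''v|$ outside an event of probability $e^{-cl}$ given $A'$. On that event we use $\sigma_2(A')$ in place of $\|A'\|$. Then (R1) gives
\[
\chi_1\le-\E\log\|A'\|+Cl+Cke^{-cl},\qquad\chi_1+\chi_2\le-\E\log|\det A'|+Cl,
\]
with constants independent of $k$ and $l$. Put $\lambda=\alpha\chi_1$ if $\alpha\le1$, and $\lambda=(2-\alpha)\chi_1+(\alpha-1)(\chi_1+\chi_2)$ otherwise. Then
\begin{equation}\label{lambda}
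\lambda\le-\E\log\varphi^\alpha(A')+Cl+Cke^{-cl}.
\end{equation}
Choose $l$ large and then $k$ large. By (\ref{positive}), (\ref{entropy}) and (\ref{lambda}) we have $h>\lambda$, that is, $\Lambda(h)>\alpha$. Theorem \ref{measures} gives $\dim_HK(\tau)\ge\alpha$ almost surely.

\subsection{Standard Random Fractals ($V=\infty$)}

Again fix $0<\alpha<\alpha_\infty$. To a node $i=i'i''$ with $|i'|=k$ and $|i''|=l$ give the weight
\[
W_i=\varphi^\alpha(f_{i'})\big/\big(M^l\,\E Z_k(\alpha)\big).
\]
Then $\E\sum W_i=1$ and $\max W_i<1$. Multiplying the weights through successive groups of $k+l$ levels gives an $L^2$-bounded Mandelbrot cascade \cite{KP}, and so a random measure $\mu_\tau$ on $K(\tau)$. Its mean $\mu$ is the measure of the IFS, with constant environment, in which $\Pr(g_1=g)=\E\sum_iW_i1_{\{f_i=g\}}$.

Put $\bar h=-\E\sum W_i\log W_i$. The estimate (\ref{lambda}) holds for this IFS, and $\bar h\ge\log\E Z_k(\alpha)-\E\log\varphi^\alpha(A')$. So $\Lambda(\bar h)>\alpha$ for suitable $k$ and $l$. Each map occurs at most once on each level of the tree. Concavity of $-x\log x$ therefore gives $H(G_n)\ge n\bar h$, and so $h\ge\bar h$.

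We use the spine description of the probability $\Pr(d\tau)\mu_\tau(dx)$; see \cite{Ly}. The groups of levels along the branch of $x$ are i.i.d., with maps $g_i$ as above, so that $x=X$. The subtrees leaving the spine are independent and have the original law. The product $W^{(r)}$ of the first $r$ weights on the spine is $e^{-r\bar h+o(r)}$. Since $g\mu\le C\mu$ for each value $g$ of $g_1$,
\[
\E\big(\mu_\tau(Q_s)\mid\text{spine}\big)\le C\sum_{r\ge0}W^{(r)}\,(G_r\mu)(Q_s).
\]

Apply Theorem \ref{mass}. Its right side increases with $\beta_1$ and with $\beta_2$. So by (\ref{betas}) we may replace these by $\min\{\bar h,\chi_1\}$ and $\min\{\bar h,\chi_1+\chi_2\}$. The right side then equals $s\Lambda(\bar h)-o(s)$ at $r=0$, and it decreases in $r$ at rate at most $\bar h$. Hence every term with $r\le s/\chi_1$ is at most $e^{-s\Lambda(\bar h)+o(s)}$. The same bound holds for the sum of the remaining terms, because $\bar h/\chi_1\ge\Lambda(\bar h)$.

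By Markov's inequality and the Borel--Cantelli lemma, $\mu_\tau(Q_s)\le e^{-s\Lambda(\bar h)+o(s)}$ almost surely. So $\dim_HK(\tau)\ge\alpha$ with positive probability. Finally, $K(\tau)$ is a union of affine images of $M$ independent copies of itself. Thus $q=\Pr(\dim_HK(\tau)<\alpha)$ satisfies $q=q^M$, and so $q=0$. \qed

\section{Generalizations}

For finite $V$ the uniform choice of screens played little part. The same proof applies to other random code trees that split at necks into i.i.d.\ units whose lengths have exponential tails, provided that the maps across a unit form a non-degenerate family.

Some hypothesis such as non-degeneracy is needed, as the carpets of Bedford and McMullen show. We have not treated reducible families, overlapping similitudes, projective maps, or higher dimensions. When exact overlaps do occur, Theorem \ref{measures} still gives the dimensions of the measures, but we have not identified the dimensions of the sets.

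\end{document}
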